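\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Two-dimensional symmetry of triple junctions]{Triple junctions as maps into a Hilbert space, and their two-dimensional symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

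\begin{abstract}
We study bounded minimal solutions of $\Delta u=\nabla W(u)$ in $\R^n$, for a triple well potential with unique nondegenerate heteroclinics and any surface tensions obeying the strict triangle inequality. If one blow-down of $u$ is a triple junction cone, we show that $u$ is a map from $\R^{n-2}$ into a compact subset of a Hilbert space of planar profiles. The main application is a theorem of De Giorgi type, valid in every dimension: $u$ depends on two variables only, provided the planar junction is unique and, for $n\ge4$, nondegenerate. We also classify the bounded minimal solutions in $\R^3$, with no assumption at infinity or on the planar junctions.
\end{abstract}

\section{Introduction and Statements}

Entire solutions of phase transition systems form a hierarchy. The wells of the potential are joined by heteroclinic orbits, and two such orbits may in turn be joined by a planar solution, the heteroclinic double layers of \cite{abg}, \cite{scha}. Smyrnelis \cite{smy} reduced the second step to the first, by treating the solution as an orbit in a Hilbert space of one-dimensional profiles. Here we go up one level, to solutions in which three phases meet. We prove that minimality forces a description of the same kind on them, and we deduce a symmetry theorem from it.

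We consider the system and the energy
\begin{equation}\label{system}
\Delta u=\nabla W(u),\quad u:\R^n\to\R^m,\qquad E_\Omega(u)=\int_\Omega\cL(u),\quad \cL(u)=\tfrac12|\nabla u|^2+W(u),
\end{equation}
with $n\ge2$. A solution is \emph{minimal} if compactly supported perturbations do not lower its energy. Indices are taken modulo $3$, and $\sigma_i$ is the infimum of $\int_\R\cL(v)$ over the curves $v$ going from $a_i$ to $a_{i+1}$. Our hypotheses are the following.
\begin{itemize}
\item[(W1)] $W\in C^\infty(\R^m;[0,\infty))$ has exactly three zeros $a_1,a_2,a_3$, with $D^2W(a_i)>0$, and $\nabla W(u)\cdot u>0$ for $|u|\ge M_0$.
\item[(W2)] $\sigma_i<\sigma_{i+1}+\sigma_{i+2}$ for each $i$.
\item[(W3)] The minimal heteroclinic $e_i$ from $a_i$ to $a_{i+1}$ is unique up to translations, and $e_i'$ spans the kernel of $-\partial_t^2+D^2W(e_i)$ in $L^2(\R;\R^m)$.
\end{itemize}
Under (W1) and (W2) minimal heteroclinics exist \cite{sz} and converge exponentially. They satisfy $\int|e_i'|^2=\sigma_i$, and we normalize them by $\int t|e_i'|^2\dd t=0$. Bounded solutions take values in the ball $\{|u|\le M_0\}$, and the projection onto this ball lowers the energy. We may therefore assume that $D^2W$ and $D^3W$ are bounded.

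Let $\tau_1,\tau_2,\tau_3\in\R^2$ be unit vectors, in counterclockwise order, satisfying Young's law $\sum\sigma_i\tau_i=0$, and let $\nu_i=\tau_i^\perp$. For $z=(x,y)\in\R^2\times\R^{n-2}$ we set
\[
\ell_i(z)=\nu_i\cdot x,\qquad Y_i=\{\ell_{i-1}>0>\ell_i\},\qquad \Sigma_i=\{s\tau_i:s\ge0\}\times\R^{n-2},\qquad \Sigma=\textstyle\bigcup_i\Sigma_i .
\]
The \emph{sheet} $\Sigma_i$ separates $Y_i$ from $Y_{i+1}$, and the three sheets meet along the \emph{spine} $\{x=0\}$. Near $\Sigma_i$ we write $x=s\tau_i+t\nu_i$ and $\zeta=(s,y)$. We say that $u$ has a \emph{triple junction at infinity} if, after an orthogonal change of variables,
\begin{equation}\label{blow}
u(R_k\,\cdot)\to\textstyle\sum_i a_i\mathbf 1_{Y_i}\quad\text{in }L^1_{\rm loc}(\R^n),\ \text{ for some sequence }R_k\to\infty.
\end{equation}

\subsection{Reduction to a Hilbert space}
The points of $\R^2$ that are closer to the $i$-th ray than to the other two form a sector $\{s>0,\ t\in I_i(s)\}$. Fix $\kappa>0$ with $[-2\kappa s,2\kappa s]\subset I_i(s)$, and an even cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Let $J_0:\R^2\to\R^m$ be a smooth map which, for $s\ge1$ in the $i$-th sector, equals $\chi(t/\kappa s)e_i(t)+(1-\chi(t/\kappa s))e_i(\pm\infty)$ when $\pm t\ge0$. On the affine Hilbert space $\cH=J_0+H^1(\R^2;\R^m)$ we define the renormalized energy
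\[
\cE(J_0+v)=\int_{\R^2}\Big[\tfrac12|\nabla v|^2+W(J_0+v)-W(J_0)-\Delta J_0\cdot v\Big].
\]
Since $\Delta J_0-\nabla W(J_0)$ decays exponentially, $\cE$ is finite and $C^{1,1}$. Under compactly supported perturbations it varies exactly as $E$ does. The effective potential is $\cW=\cE-\inf\cE$, and $F=\{\cW=0\}$.

\begin{theorem}\label{thm1}
Assume {\rm(W1)--(W3)}, and let $u$ be a bounded minimal solution satisfying \eqref{blow}. Then $\cE$ attains its infimum, and the following hold after a translation in $x$.
\begin{itemize}
\item[(i)] $|u(z)-a_i|+|\nabla u(z)|\le C\ex^{-c\dist(z,\Sigma)}$ for $z\in Y_i$.
\item[(ii)] The slices $U(y)=u(\cdot,y)$ lie in a compact subset of $\cH$.
\item[(iii)] If $n=2$, then $u\in F$. If $n\ge3$, then for every $y_0$ and $R\ge1$,
\[
\int_{B_R(y_0)}\Big[\tfrac12\|\nabla U\|_{L^2(\R^2)}^2+\cW(U)\Big]\dd y\le CR^{n-3}.
\]
\end{itemize}
The constants depend only on $W$ and $n$.
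\end{theorem}

No nontrivial translate of an element of $\cH$ lies in $\cH$. Hence $F$ represents, modulo translations, the minimal planar solutions satisfying \eqref{blow}. We call its elements \emph{planar junctions}.

Planar solutions with three phases were first constructed by Bronsard, Gui and Schatzman \cite{bgs} under symmetry assumptions. Minimal ones were obtained without symmetry by Alikakos and Geng \cite{ag} and by Sandier and Sternberg \cite{ss}. Geng \cite{geng1}, \cite{geng2} then proved the uniqueness of the blow-down and the convergence to heteroclinics along the rays. These results concern $n=2$. For $n=3$, Young's law was derived in \cite{aad} from assumed asymptotics.

\subsection{First application: two-dimensional symmetry}
For the scalar equation, Savin \cite{savin} proved that minimal solutions with a flat blow-down are one-dimensional (see also \cite{wang}). Alikakos \cite[\S4]{alik} proposed an analogue of De Giorgi's conjecture for systems: hyperplanes are replaced by cylindrical cones, and the solution should be invariant along the spine. For sharp interfaces, the corresponding regularity theorems at a triple junction are due to Taylor \cite{taylor} and Simon \cite{simon}. Our main result proves this invariance for the triple junction.

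\begin{theorem}\label{thm2}
Assume {\rm(W1)--(W3)}, and that the planar junction is unique: $F=\{J\}$. If $n\ge4$, assume also that
\begin{equation}\label{nondeg}
\Delta\psi=D^2W(J)\psi\ \text{ has no nonzero solution in }L^2(\R^2;\R^m).
\end{equation}
Then every bounded minimal solution in $\R^n$ with a triple junction at infinity is, up to an isometry of $\R^n$, of the form $u(x,y)=J(x)$.
\end{theorem}

Condition \eqref{nondeg} holds if the only bounded Jacobi fields of $J$ are the combinations of $\partial_1J$ and $\partial_2J$, since these are not square integrable. It does not provide a spectral gap: the essential spectrum of the linearized operator starts at $0$. This separates our problem from the Liouville theorem for Hilbert-valued minimizers in \cite{af}, where a symmetry assumption produces a gap.

Geng \cite{geng3} recently classified the planar minimal solutions for the potential below, and suggested the study of their rigidity in higher dimensions. For this potential all our hypotheses can be verified.

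\begin{corollary}\label{cor}
Let $W(u)=|u|^4-|u|^2-\frac23u_1^3+2u_1u_2^2+\frac23$ on $\R^2$, whose wells $a_i$ are the cube roots of unity. In every dimension, a bounded minimal solution with a triple junction at infinity coincides, up to an isometry, with
\[
u_*(x)=\frac{\sum_i\ex^{\sqrt2\,a_i\cdot x}\,a_i}{\sum_i\ex^{\sqrt2\,a_i\cdot x}}.
\]
\end{corollary}

\subsection{Second application: minimal solutions in $\R^3$}
In dimension three neither \eqref{blow} nor any hypothesis on $F$ is needed.

\begin{theorem}\label{thm3}
Assume {\rm(W1)--(W3)}. Up to an isometry, a bounded minimal solution in $\R^3$ is one of the following:
\begin{itemize}
\item[(i)] a constant $a_i$;
\item[(ii)] a heteroclinic $e_i(\nu_i\cdot x)$;
\item[(iii)] a planar junction $J(x)$, $J\in F$;
\item[(iv)] a connecting orbit $\R\ni y\mapsto U(y)\in\cH$ of finite action, satisfying the equipartition relation $\frac12\|U'\|_{L^2}^2=\cW(U)$, whose limit sets at $-\infty$ and $+\infty$ are disjoint compact connected subsets of $F$.
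\end{itemize}
In particular, if the planar junction is unique, every bounded minimal solution in $\R^3$ depends on at most two variables.
\end{theorem}

Case (iv) is the counterpart of the double layers of \cite{smy}, with planar junctions in place of heteroclinics. In the plane, the analogous description of two-phase minimal solutions is due to Fusco \cite{fusco} and to Sandier and Sternberg \cite{ss}.

\subsection{The method, and other questions}
For systems there is no maximum principle and no Modica inequality. We rely instead on the stress-energy tensor (cf.\ \cite{gui}, \cite{alik}), which we test with the bending fields of linear elasticity: those of a Kirchhoff--Love plate on the sheets, glued to those of an Euler--Bernoulli beam at the spine. The resulting Lemma \ref{moment} says that the heights of the three sheets, reflected as in \cite{simon}, are almost harmonic. It needs no information on the core of the junction. In the plane, a first moment identity of this kind appears in \cite{geng3}.

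We use this lemma three times. It first gives an improvement of flatness, and then the reduction to $\cH$. Applied to the difference of two stress tensors, it finally replaces the missing spectral gap.

We do not construct orbits of type (iv). We also do not know whether \eqref{nondeg} can be removed for $n\ge4$.

\section{Properties of minimal solutions and of minimal partitions}

In this section and the next, only (W1) and (W2) are used, and $u$ is a bounded minimal solution. Constants $c,C>0$ depend on $W$, $n$ and the exponents being fixed. We use the following known facts.

\smallskip
(A) All derivatives of $u$ are bounded, and $E_{B_r}(u)\le Cr^{n-1}$ \cite{af}. Fix a small $q>0$, and say that $u$ is \emph{in phase $i$} at $z$ if $|u(z)-a_i|\le q$. If this holds throughout $B_r(z)$, then $u-a_i$ and its derivatives are $O(\ex^{-cr})$ at $z$.

(B) If $u_k$ are bounded minimal solutions and $R_k\to\infty$, a subsequence of $u_k(R_k\cdot)$ converges in $L^1_{\rm loc}$ to $\sum a_i\mathbf 1_{P_i}$, where $P$ is a minimal partition of $\R^n$ for the tensions $\sigma_i$. This follows from \cite{baldo} and the usual gluing on a thin shell. We let $P_i$ be the open set of points near which the limit is $a_i$ a.e. The convergence is locally uniform in $P_i$, by the density estimate \cite[Theorem A]{af}.

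(C) Minimal partitions are compact in $L^1_{\rm loc}$, with convergence of the energies, and satisfy the monotonicity formula. The minimal cones in the plane have one phase, two phases separated by a line, or three sectors obeying Young's law \cite{white1}, \cite[\S\S4,5]{alik}. Outside a set of dimension at most $n-3$, every point has a tangent cone invariant in $n-2$ directions \cite{white2}. There is $c>0$ such that $|P_i\cap B_r(z)|\le cr^n$ implies $|P_i\cap B_{r/2}(z)|=0$ (the infiltration lemma \cite{leo}). Where only two phases occur, $P$ minimizes perimeter and De Giorgi's regularity theorem applies \cite{giusti}.

\subsection*{Flatness}
A \emph{model} is the image of $(\ell_1,\ell_2,\ell_3)$ under an isometry of $\R^n$. It has its own sectors, sheets and spine. We say that $(\ell',w)$ \emph{confines} $u$ in a ball $B$ if, for each $i$, $u$ is in phase $i$ on $B\cap\{\ell'_{i-1}>w,\ \ell'_i<-w\}$. The \emph{flatness} $\beta(z,r)\le1$ is the infimum of $w/r$ over the pairs that confine $u$ in $B_r(z)$. The spine may be far away, so that flat configurations with one or two phases are included. The flatness $\beta_P$ of a partition is defined in the same way. For convergent sequences as in (B) or (C), in the rescaled variables,
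\begin{equation}\label{sc}
\beta_P(z,r)\le\liminf\beta_k(z,r),\qquad \limsup\beta_k(z_k,r_k)\le2\beta_P(z,2r)\quad\text{if }(z_k,r_k)\to(z,r),\ r>0.
\end{equation}

\begin{lemma}\label{geom}
Suppose $(\ell',w')$ and $(\ell'',w'')$ confine $u$ in $B_r(z)$, with $w=w'+w''\le cr$, and that the sheet $\Sigma_i'$ meets $B_{r/2}(z)$. Then $|\ell_i'-\ell_i''|\le Cw$ in $B_r(z)$, and $\Sigma_i'\cap B_{r/2}(z)$ lies within distance $Cw$ of $\Sigma_i''$.
\end{lemma}
\begin{proof}
Let $p\in\Sigma_i'\cap B_{3r/4}(z)$. Within distance $Cw$ of $p$ there are points of $Y_i'$ and of $Y'_{i+1}$ at distance more than $w$ from the sheets of both models. The two models give them the same phase. Thus $p$ is within $Cw$ of both $Y_i''$ and $Y''_{i+1}$, hence of $\Sigma_i''$. These points $p$ fill a disc of radius $cr$, so $\nabla\ell_i''=\pm\nabla\ell_i'+O(w/r)$. The position of phase $i$ fixes the sign.
\end{proof}

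\begin{lemma}\label{reif}
For every $\eta>0$ there is $\delta>0$ such that a minimal partition with $\beta_P(0,1)\le\delta$ satisfies $\beta_P(z,r)\le\eta$ whenever $B_r(z)\subset B_{1/2}$.
\end{lemma}
\begin{proof}
We may take $\eta$ small. Suppose that $\beta_{P^k}(0,1)\to0$ and $\beta_{P^k}(z_k,r_k)>\eta$. Then $r_k\to0$. By enlarging $r_k$, we arrange that $\beta_{P^k}(z_k,r)\le\eta$ for $2r_k\le r\le1/2$. The partitions $(P^k-z_k)/r_k$ subconverge to a minimal partition $Q$ with
\[
\beta_Q(0,2)\ge\eta/2,\qquad\beta_Q(0,R)\le\eta\quad\text{for }R\ge2.
\]
In $B_1$ the $P^k$ subconverge to a model. By monotonicity, all density ratios of $Q$ are at most $\Theta$, the density of a model on its spine. For each large $R$, take a model confining $Q$ in $B_R$ with width $2\eta R$.

Suppose that its spine misses $B_{R/2}$ for a sequence $R\to\infty$. Then $B_{2cR}$ meets at most one sheet. By the infiltration lemma and De Giorgi's theorem, $Q$ has one phase, or two phases separated by a hyperplane. Thus $\beta_Q(0,2)=0$, a contradiction.

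Otherwise, fix $R$ for which the spine meets $B_{R/2}$ at a point $p$. Consider the two-dimensional discs of radius $R/8$ orthogonal to the spine, and centred on it within distance $R/8$ of $p$. By the infiltration lemma, the boundary of such a disc meets only the phases $i$ and $i+1$ near the $i$-th sheet, and only the expected phase elsewhere. By the Knaster--Kuratowski--Mazurkiewicz lemma, the disc contains a point of $\overline{Q_1}\cap\overline{Q_2}\cap\overline{Q_3}$. All tangent cones at such a point have three phases, again by infiltration. Almost every disc misses the exceptional set in (C), and therefore contains a point of density $\Theta$.

By monotonicity, $Q$ is a cone about each of these points. It is then invariant under their differences, which span at least $n-2$ dimensions. Hence $Q$ is a model, and again $\beta_Q(0,2)=0$.
\end{proof}

\subsection*{Layers}
Let $(\zeta,t)\in\R^{n-1}\times\R$ be orthonormal coordinates, and let $D_r$ denote balls in $\R^{n-1}$. Write $a^-=a_i$, $a^+=a_{i+1}$, $\sigma=\sigma_i$, and let $e$ be a minimal heteroclinic from $a^-$ to $a^+$. We say that $u$ has a \emph{layer} of radius $r$ and width $w\in[1,r/4]$ if it is in the phase of $a^\pm$ on $\{|\zeta|<3r,\ w<\pm t<3r\}$. We then set, on $D_{2r}\times\R$,
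\[
\hat u=\chi(t/r)u+(1-\chi(t/r))a^\pm\quad\text{for }\pm t\ge0.
\]
For a curve $v$ from $a^-$ to $a^+$, let $\cW_1(v)=\int_\R\cL(v)-\sigma\ge0$. For a map $v(\zeta,t)$, the \emph{excess} is
\[
\cX_v(\zeta)=\tfrac12\|\nabla_\zeta v\|^2_{L^2(\R)}+\cW_1(v(\zeta,\cdot)),\qquad \cX=\cX_{\hat u}.
\]
The stress-energy tensor $T(u)=\cL(u)I-(\partial_\alpha u\cdot\partial_\beta u)_{\alpha\beta}$ is symmetric and divergence free. A prime denotes the block of a tensor tangent to the $\zeta$ directions. By (A), $|\hat u-a^\pm|+|\nabla\hat u|\le C\ex^{-c(|t|-w)}$ for $\pm t\ge w$. Hence
\begin{equation}\label{Nest}
\Big|\int_{-r}^r\cL(u)\dd t-\sigma\Big|+\Big|\int_{-r}^rT'\dd t-\sigma I\Big|\le C\cX+C\ex^{-cr}.
\end{equation}

\begin{lemma}\label{layer}
In a layer of radius $r$ the following hold.
\begin{itemize}
\item[(i)] Let $v=\hat u$ outside $D\times\R$, with $D\Subset D_{2r}$, and let $|v-a^\pm|+|\nabla v|\le C\ex^{-cr}$ for $r\le\pm t\le2r$. Then $\int_D\cX\le\int_D\cX_v+C\ex^{-cr}$.
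\item[(ii)] Let $1\le\rho\le r$ and $w'\ge1$. Suppose that, over $D_{\rho+1}$, the map $\hat u$ and its gradient converge exponentially away from a slab $\{|t-p\cdot\zeta-t_0|\le w'\}\subset\{|t|\le r/2\}$, with $|p|\le1$. Then $\fint_{D_\rho}\cX\le C(|p|^2+w'/\rho)$.
\item[(iii)] For $\phi\in C_c^\infty(D_r)$,
\[
\Big|\int\!\!\int_{-r}^r t\,T':D^2\phi\Big|\le C\ex^{-cr}\|\phi\|_{C^2},\qquad
\Big|\int\langle\nabla_\zeta\hat u,\hat u_t\rangle_{L^2(\R)}\cdot\nabla\phi\Big|\le C\ex^{-cr}\|\phi\|_{C^1}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
For (i), compare $u$ with $u+\chi(t/r)(v-\hat u)$. For (ii), take $v=e(t-p\cdot\zeta-t_0)$ over $D_\rho$, and interpolate linearly with $\hat u$ over $D_{\rho+1}\setminus D_\rho$, where $\cX_v\le Cw'$. For (iii), let $\nu$ be the unit vector in the $t$ direction. The symmetric gradient of $\phi\nu-t\nabla\phi$ is $-tD^2\phi$. Test $\dv T=0$ with this field and with $\phi\nu$, both multiplied by $\chi(t/r)$.
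\end{proof}

\subsection*{The moment inequality}
Let $S$ be a smooth symmetric tensor field on $\R^n$ with $\dv S=0$, and let $\lambda\in\{0,1\}$. Let $h=(h_1,h_2,h_3)$ be a locally bounded function of $\zeta=(s,y)$, $s>0$. In the coordinates of the $i$-th sheet we set
\[
N_i=\int_{|t|<\kappa s}S'\dd t,\qquad M_i=\int_{|t|<\kappa s}t\,S'\dd t,
\]
\[
\cR(\zeta)=\sum_i\Big(s\,|N_i-\lambda\sigma_iI|+|M_i-\sigma_ih_iI|+s\int_{t\in I_i(s),\,|t|\ge\kappa s}|S|\dd t\Big).
\]
We extend $\cR$ evenly in $s$. Write $h=h^{\rm ev}+h^{\rm odd}(1,1,1)$, with $\sum\sigma_ih_i^{\rm ev}=0$. Let $\bar h$ be the function on $\R^{n-1}$ obtained by extending $h^{\rm ev}$ evenly and $h^{\rm odd}$ oddly. Finally, let $K_r$ be a radial mollifier on $\R^{n-1}$ supported in $D_r$.

\begin{lemma}\label{moment}
If $\phi\in C_c^\infty(D_r(\zeta_0))$ and $|D^j\phi|\le r^{-j}$ for $j\le3$, then
\[
\Big|\int\bar h\,\Delta\phi\Big|\le Cr^{-2}\int_{D_{Cr}(\zeta_0)}\cR .
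\]
In particular, for all $r>0$ and $\zeta\in\R^{n-1}$,
\begin{equation}\label{dyadic}
|K_r*\bar h-K_{2r}*\bar h|(\zeta)\le C\fint_{D_{Cr}(\zeta)}\cR .
\end{equation}
\end{lemma}
\begin{proof}
Let $\omega_i=\chi(t/\kappa s)$ in the $i$-th sector, and $\omega_i=0$ elsewhere. If $\zeta_0$ is at distance more than $2r$ from $\{s=0\}$, we may suppose it lies in $\{s>0\}$. It then suffices to test $\dv S=0$ with $\omega_i(\phi\nu_i-t\nabla\phi)$, whose gradient is at most $Cs/r^2$.

Otherwise, after enlarging $r$, we may take $\zeta_0=0$. Consider triples $(\phi_i)$ obeying the same bounds as $\phi$, and such that
\[
\textstyle\sum_i\sigma_i\phi_i(0,y)=0,\qquad\partial_s\phi_i(0,y)=\psi(y)\ \text{ for all }i.
\]
Then $\phi_i(0,y)=\xi(y)\cdot\nu_i$ for a unique $\xi(y)\in\R^2$. Define
\begin{align*}
X_0&=\xi(y)+\psi(y)x^\perp-\nabla_y(x\cdot\xi(y)),\\
Z_i&=\chi(s/r)\big[(\xi\cdot\tau_i)\tau_i-s\nabla_y(\xi\cdot\tau_i)\big],\qquad X_i=\phi_i\nu_i-t\nabla_\zeta\phi_i+Z_i,\\
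X&=\chi(|x|/r)X_0+\textstyle\sum_i\omega_i\big(X_i-\chi(|x|/r)X_0\big).
\end{align*}
For $|x|\le r$, the symmetric gradient $\nabla^{\rm sym}X_0$ is $O(|x|/r^2)$. Since $x^\perp=s\nu_i-t\tau_i$, Taylor's formula in $s$ shows that, on the support of $\omega_i$,
\[
|X_i-X_0|\le C|x|^2/r^2,\qquad|\nabla(X_i-X_0)|\le C|x|/r^2.
\]
For $|x|\ge r$ we have $|\nabla X|\le C/r$. Thus $X$ is Lipschitz, is supported in $B_{Cr}$, and satisfies $|\nabla^{\rm sym}X|\le C|x|/r^2$.

In the wedge $\{|t|<\kappa s\}$, $\nabla^{\rm sym}X=\nabla^{\rm sym}Z_i-tD^2\phi_i$. This tensor is tangential, and $|\nabla^{\rm sym}Z_i|\le Cs/r^2$. Young's law gives
\[
\sum_i\sigma_i\int_{s>0}\dv Z_i=-\int\xi\cdot\sum_i\sigma_i\tau_i\dd y=0.
\]
Hence the identity $\int S:\nabla X=0$ yields
\[
\Big|\sum_i\sigma_i\int_{s>0}h_i\Delta\phi_i\Big|\le Cr^{-2}\int_{D_{Cr}}\cR .
\]
Split $\phi$ into its even and odd parts in $s$. Apply this inequality to $\phi_i=c_i\phi^{\rm ev}$, with $\sum\sigma_ic_i=0$, and to $\phi_i=\phi^{\rm odd}$. This proves the first claim. The second follows because $K_1-K_2$, being radial with integral zero, is the Laplacian of a function supported in $D_2$.
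\end{proof}

\section{Improvement of flatness}

\begin{lemma}\label{improve}
For every $\gamma\in(0,1)$ there are $\theta,\rho\in(0,1)$ with the following property. Suppose that $b\le\rho$, $bR\ge1/\rho$, and
\[
\beta(z',r)\le b\,(R/r)^\gamma\quad\text{whenever }B_r(z')\subset B_R(z),\ r\ge\rho R.
\]
Then $\beta(z,\theta R)\le b/2$.
\end{lemma}
\begin{proof}
Consider a sequence of such configurations with $\rho\to0$, and omit its index. Thus $b\to0$ and $w=bR\to\infty$. It suffices to show that, along a subsequence, $\beta(z,\theta R)\le C\theta b$ for each small $\theta$, with $C$ independent of the sequence. After an isometry, $(\ell,2w)$ confines $u$ in $B_R(z)$. Suppose first that $z$ is within $R/8$ of the spine. We may then assume that $|z|\le R/8$ and $z/R\to z_\infty$.

\emph{Step 1: the limit heights.} Let $p$ range over a countable subset of $\Sigma\cap B_{1/2}$ that is dense in the sheets and in the spine, and let $r\le1/8$ be rational. Choose a model $\ell^{p,r}$ confining $u$ in $B_{rR}(Rp)$ with width $2wr^{1-\gamma}$. If $p\in\Sigma_i$, Lemma \ref{geom} shows that, along a subsequence,
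\[
w^{-1}(\ell_i-\ell_i^{p,r})(R\,\cdot)\to g_i^{p,r}.
\]
The limit is affine and bounded by $C$ on $B_r(p)$. It does not depend on $t$, because the gradients of $\ell_i$ and $\ell_i^{p,r}$ have length one. Applying Lemma \ref{geom} in small balls, we find
\[
|g_i^{p,r}-g_i^{p',r'}|\le C(r^{1-\gamma}+r'^{1-\gamma})\quad\text{on }\Sigma_i\cap B_{r/2}(p)\cap B_{r'/2}(p').
\]
Hence there are continuous functions $H_i$ on $\Sigma_i\cap B_{1/2}$, with $|H_i|\le C$, such that
\begin{equation}\label{Hg}
|H_i-g_i^{p,r}|\le Cr^{1-\gamma}\quad\text{on }\Sigma_i\cap B_{r/2}(p).
\end{equation}
Set $h_i(\zeta)=wH_i(\zeta/R)$. For fixed $\delta>0$, the transition from phase $i$ to phase $i+1$ over $\{s\ge\delta R\}$ takes place in $\{|t-h_i|\le o(w)\}$.

\emph{Step 2: the $H_i$ are harmonic.} Take a layer along $\Sigma_i$ whose radius $r$ is a fixed small multiple of $R$. By Lemma \ref{layer}(ii), $\fint\cX\le Cw/r\to0$. By Step 1 and (A), $\int|t-h_i|\cL(u)\dd t\le o(w)(1+\cX)$. Together with \eqref{Nest}, this gives
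\begin{equation}\label{Mest}
\fint_{D_r}\Big|\int_{-r}^rt\,T'\dd t-\sigma_ih_iI\Big|=o(w).
\end{equation}
By Lemma \ref{layer}(iii), $H_i$ is harmonic for $s>0$.

\emph{Step 3: the conditions on the spine.} We apply Lemma \ref{moment} with $S=T(u)$, $\lambda=1$, and test functions supported in balls of radius $cR$ centred on the spine. We claim that $\int\cR=o(wR^{n-1})$ over the region involved, which we split into three parts.

Where $s\le C_0w$, we have $\cR\le Cw(1+\sum_i\int_{I_i(s)}\cL(u)\dd t)$. By (A), the energy in this tube is at most $CwR^{n-2}$. Its contribution is therefore $O(w^2R^{n-2})=o(wR^{n-1})$.

Where $C_0w\le s\le\delta R$, with $C_0$ large, we use layers of radius $cs$. There $\fint\cX\le Cw/s$, and $\cR\le Cs\cX+Cw(1+\cX)$. The contribution is at most $C\delta wR^{n-1}$.

Where $s\ge\delta R$, we use layers of radius $\epsilon R$, with $\epsilon\ll\delta$. By Step 2, $H_i$ is smooth there. The transition thus lies in a slab of slope at most $C_\delta b$ and width $(C_\delta\epsilon^2+o(1))w$. Lemma \ref{layer}(ii) gives $\fint\cX\le(C_\delta\epsilon+o(1))b$. By \eqref{Nest} and \eqref{Mest}, the contribution is at most $(C_\delta\epsilon+o(1))wR^{n-1}$.

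Letting $\epsilon\to0$ and then $\delta\to0$ proves the claim. Hence the reflected function $\bar H$ is harmonic in $D_{1/3}$, and $|D^2H_i|\le C$ in $\Sigma_i\cap B_{1/4}$.

\emph{Step 4: the new model.} At a point of the spine, the first order Taylor polynomials of the $H_i$ have the form $(\xi_0+Ay)\cdot\nu_i+\omega s$. They are equal to $X\cdot\nu_i$ for the Killing field $X=\xi_0+Ay+\omega x^\perp-A^{\top}x$. On a single sheet, every affine function is the normal component of a Killing field. Now either $z_\infty$ is within $C\theta$ of the spine, or $B_{2\theta}(z_\infty)$ meets at most one sheet. In both cases there is a Killing field $X$ with
\[
|H_i-X\cdot\nu_i|\le C\theta^2\quad\text{on }\Sigma_i\cap B_{2\theta}(z_\infty),\quad i=1,2,3.
\]
The flow of $X$ provides models $\tilde\ell$ with $w^{-1}(\ell_i-\tilde\ell_i)(R\,\cdot)\to X\cdot\nu_i$.

Cover $\Sigma\cap\overline{B_{3\theta/2}}(z_\infty)$ by finitely many balls $B_{r/4}(p)$ with $r^{1-\gamma}\le\theta^2$, such that either $p$ is on the spine or $B_r(p)$ meets a single sheet. By \eqref{Hg}, $|\tilde\ell_i-\ell_i^{p,r}|\le C\theta^2w$ in $B_{rR}(Rp)$, for each sheet $\Sigma_i$ containing $p$. It follows that $(\tilde\ell,C\theta^2w)$ confines $u$ in $B_{\theta R}(z)$, as required.

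If $z$ is at distance more than $R/8$ from the spine, then $B_{cR}(z)$ meets at most one sheet. We argue in this ball in the same way, without Step 3.
\end{proof}

\begin{proposition}\label{confine}
Let $\mu\in(0,1)$.
\begin{itemize}
\item[(i)] Assume \eqref{blow}. For every $y_0$ there is $\xi(y_0)\in\R^2$ such that, for all $r\ge1$, the translate of $\ell$ with spine $\{x=\xi(y_0)\}$ confines $u$ in $B_r(\xi(y_0),y_0)$ with width $Cr^\mu$.
\item[(ii)] Assume \eqref{blow}. Suppose that $u$ is in no phase at $z=(x,y_0)$, and that $d=|x-\xi(y_0)|\ge C$. Then, for some $i$ and all $r\in[C,cd]$, $u$ has a layer centred at $z$ with normal $\nu_i$, radius $r$ and width $Cr^\mu$.
\item[(iii)] If a blow-down of $u$ consists of two half-spaces, then at every point in no phase there are such layers for all $r\ge C$, with the normal of the blow-down.
\end{itemize}
\end{proposition}
\begin{proof}
In all cases $\beta(0,R_k)\to0$. Let $\bar\beta(r)=\sup_z\beta(z,r)$, and take $\theta,\rho$ from Lemma \ref{improve} with $\gamma=1-\mu$.

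\emph{Step 1: $\bar\beta(r)\to0$ as $r\to\infty$.} Let $\delta$ be smaller than the constant of Lemma \ref{reif} for $\eta=\rho/4$. Choose $j_0$ with $2^{-j_0}\rho\le\delta$, and set $\theta_0=\theta^{j_0}/4$. We claim that there is $R_\delta$ such that
\begin{equation}\label{keep}
R\ge R_\delta\ \text{ and }\ \beta(z,R)\le\delta\quad\Longrightarrow\quad\beta(z,\theta_0R)\le\delta.
\end{equation}
Otherwise, rescale a sequence of counterexamples to the unit ball. By \eqref{sc} and Lemma \ref{reif}, the following statement holds for $j=0$: for each $\epsilon>0$ and all large $k$,
\[
\beta_k(z,r)\le2^{-j}\rho\quad\text{whenever }B_{\theta^{-j}r}(z)\subset B_{1/4},\ r\ge\epsilon.
\]
Lemma \ref{improve} with $b=2^{-j}\rho$ takes us from $j$ to $j+1$. The case $j=j_0$ is a contradiction, and \eqref{keep} follows.

Given $z$ and $r\ge R_\delta$, choose $R=\theta_0^{-l}r\in[\theta_0R_k/2,R_k/2]$. For large $k$ we have $\beta(z,R)\le\delta$. Iterating \eqref{keep} gives $\beta(z,r)\le\delta$.

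\emph{Step 2: $\bar\beta(r)\le Cr^{-\gamma}$ for $r\ge1$.} For $A>1$, let $\omega(r)=\min(r,A)^{-\gamma}$ and $\Gamma=\sup_{r\ge1}\bar\beta(r)/\omega(r)<\infty$. For large $R$, Step 1 allows us to apply Lemma \ref{improve} with
\[
b=\sup_{\rho R\le r\le R}(r/R)^\gamma\bar\beta(r)+\frac1{\rho R}\le\Gamma\omega(R)+\frac1{\rho R}.
\]
We obtain $\bar\beta(\theta R)\le(\Gamma/2+C)\omega(\theta R)$. Hence $\Gamma\le\Gamma/2+C$, with $C$ independent of $A$.

\emph{Step 3.} In each ball $B_r(z)$ we now have a confining model $\ell^{z,r}$ of width $Cr^\mu$. We compare consecutive dyadic radii by Lemma \ref{geom}. At each step the sheets near the centre move by at most $Cr^\mu$, and their normals by at most $Cr^{\mu-1}$.

For (i), start from a large radius $R_k$ and halve it repeatedly. Each time, recentre at the point where the current spine crosses $\{y=y_0\}$. We stop at a fixed large radius and at a point $z_0=(\xi(y_0),y_0)$. Now keep $z_0$ fixed and double the radius repeatedly. We find that $|\ell_i^{z_0,r}(z_0)|\le Cr^\mu$, and that $\nabla\ell_i^{z_0,r}$ converges at the rate $r^{\mu-1}$. By \eqref{blow} the limit is $\nu_i$. This proves (i).

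For (ii), note that $z$ is within $Cr^\mu$ of a sheet of $\ell^{z,r}$ for every $r$. By (i), at a radius $r$ equal to a small multiple of $d$, only one sheet meets $B_{r/2}(z)$, and its normal is $\nu_i+O(r^{\mu-1})$. By Lemma \ref{geom}, both properties persist as we halve $r$. For (iii), we do the same starting from $R_k$, and let $k\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

From now on we assume (W3). Consider a layer of radius $r$ given by Proposition \ref{confine}, with the constant $c$ there suitably reduced. Over each $\zeta\in D_{2r}$ there is a point $(\zeta,t_*(\zeta))$ in no phase, and it is itself the centre of such layers. Therefore
\begin{equation}\label{reg}
|\hat u-a^\pm|+|\nabla\hat u|\le C\ex^{-c|t-t_*|}\ \ (\pm(t-t_*)\ge0),\qquad|t_*(\zeta)-t_*(\zeta')|\le C(1+|\zeta-\zeta'|)^\mu.
\end{equation}
Let $\varrho:\R^m\to[0,1]$ be smooth, equal to $0$ on $B_q(a^\pm)$ and to $1$ outside $B_{2q}(a^\pm)$. We define the \emph{height} of the layer as the barycentre
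\[
h(\zeta)=\frac{\int t\,\varrho(\hat u(\zeta,t))\dd t}{\int\varrho(\hat u(\zeta,t))\dd t}-\frac{\int t\,\varrho(e)\dd t}{\int\varrho(e)\dd t}.
\]
It does not depend on the cutoff, it commutes with translations in $t$, and $|h-t_*|\le C$.

\begin{lemma}\label{fine}
In such a layer,
\begin{equation}\label{coer}
\|\hat u(\zeta,\cdot)-e(\cdot-h(\zeta))\|_{H^1(\R)}^2+|\nabla h(\zeta)|^2\le C\cX(\zeta).
\end{equation}
Moreover, for every $\epsilon\in(0,1)$,
\begin{equation}\label{point}
\cX(0)\le Cr^{-2+\epsilon}\big(\osc_{D_r}h\big)^2+Cr^{-4}.
\end{equation}
\end{lemma}
\begin{proof}
The denominator of the barycentre is bounded below, and its integrands are supported in $\{|t-t_*|\le C\}$. Hence $h$ is Lipschitz with respect to the $L^2$ norm of the slice, and $|\nabla h|\le C\|\nabla_\zeta\hat u\|_{L^2}$. By \eqref{reg}, the slices lie, up to translations, in a compact subset of $e+H^1$. By uniqueness, a slice on which $\cW_1$ is small is close to a translate of $e$. By nondegeneracy and Taylor's formula, its squared $H^1$ distance to these translates is then at most $C\cW_1$ (cf.\ \cite[Lemma 4.5]{scha}). The Lipschitz property of $h$ now gives \eqref{coer}.

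Set $v(\zeta,t)=\hat u(\zeta,t+h(\zeta))-e(t)$, so that $\|v\|_{H^1}^2+\|\nabla_\zeta v\|_{L^2}^2\le C\cX$.

\emph{A Caccioppoli inequality.} Let $\rho\le\rho_1<\rho_2\le2\rho\le r$, with $\rho_2-\rho_1\ge1$. Let $h_0$ be the mean of $h$ on $D_{2\rho}$, and let $\eta$ be a cutoff equal to $0$ on $D_{\rho_1}$ and to $1$ outside $D_{\rho_2}$. We use the competitor $(e+\eta v)(\zeta,t-h_0-\eta(h-h_0))$ in Lemma \ref{layer}(i). Since $\cW_1(e+\eta v)\le C\|v\|_{H^1}^2$, we get
\[
\int_{D_{\rho_1}}\cX\le C\int_{D_{\rho_2}\setminus D_{\rho_1}}\cX+\frac C{(\rho_2-\rho_1)^2}\int_{D_{2\rho}}|h-h_0|^2+C\ex^{-cr}.
\]
We fill the hole and iterate over $j\le\rho$ equal steps. For some fixed $\vartheta<1$, this gives
\begin{equation}\label{cacc}
\fint_{D_\rho}\cX\le C\vartheta^j\fint_{D_{2\rho}}\cX+\frac{Cj^2}{\rho^2}\fint_{D_{2\rho}}|h-h_0|^2+C\ex^{-cr}.
\end{equation}

\emph{Harmonic approximation.} Let $\tilde h=h-\langle v,e'\rangle/\sigma$. Then $|\tilde h-h|^2+|\nabla\tilde h|^2\le C\cX$, and
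\[
\langle\nabla_\zeta\hat u,\hat u_t\rangle=\langle\nabla_\zeta v-(e'+v_t)\nabla h,\ e'+v_t\rangle=-\sigma\nabla\tilde h+O(\cX).
\]
By Lemma \ref{layer}(iii),
\[
\Big|\int\nabla\tilde h\cdot\nabla\phi\Big|\le C\int\cX|\nabla\phi|+C\ex^{-cr}\|\phi\|_{C^1}.
\]
Put $A(\rho)=\fint_{D_\rho}\cX+r^{-5}$. By \eqref{reg} and Lemma \ref{layer}(ii), $A(\rho)\le C\rho^{\mu-1}$. The function $\tilde h(\rho\,\cdot)/(\rho\sqrt{A(\rho)})$ has bounded Dirichlet integral on $D_1$, and it is harmonic up to an error that tends to $0$ as $\rho\to\infty$. By Rellich's theorem it is close in $L^2$ to a harmonic function with bounded Dirichlet integral. Hence, for each $\theta<1/4$ and all $\rho\ge\rho_\theta$,
\[
\inf_{h_0\in\R}\fint_{D_{2\theta\rho}}|h-h_0|^2\le C\theta^2\rho^2A(\rho).
\]
Apply \eqref{cacc} at radius $\theta\rho$, with $j$ a large multiple of $|\log\theta|$. For $\theta$ small we obtain
\[
A(\theta\rho)\le C|\log\theta|^2A(\rho)\le\theta^{-\epsilon/2}A(\rho).
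\]
Iterating, $\int_{D_1}\cX\le Cr^{\epsilon/2}A(r/2)$. By \eqref{cacc} with $\rho=r/2$ and $j\simeq(\log r)^2$, this is bounded by the right-hand side of \eqref{point}.

Finally, let $h_0$ be the mean of $h$ on $D_1$. By \eqref{coer} and Poincar\'e's inequality, the squared $L^2(D_1\times\R)$ norm of $\hat u-e(t-h_0)$ is at most $C\int_{D_1}\cX$. Up to $O(\ex^{-cr})$, this difference solves a linear elliptic system with bounded coefficients. Interior estimates on unit cubes, summed in $t$, give $\cX(0)\le C\int_{D_1}\cX+C\ex^{-cr}$.
\end{proof}

\begin{corollary}\label{two}
If a blow-down of $u$ consists of two half-spaces, then $u$ is a heteroclinic $e_i(\nu\cdot z-t_0)$.
\end{corollary}
\begin{proof}
By \eqref{reg}, $\osc_{D_r}h\le Cr^\mu$. Take $\mu<1/2$ and let $r\to\infty$ in \eqref{point}. The excess vanishes identically.
\end{proof}

\begin{proof}[Proof of (i) and (ii)]
Below, $\epsilon>0$ may change from line to line. It can be made arbitrarily small by the choice of $\mu$ and of the exponent in \eqref{point}.

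Fix $y_0$ and move the origin to $(\xi(y_0),y_0)$. By Proposition \ref{confine} and Lemma \ref{geom}, $|\xi(y)|\le C(1+|y|)^\mu$. Let $\mathcal G=\{s\ge C_1(1+|y|)^\mu\}$, with $C_1$ large. Over each $\zeta\in\mathcal G$ there is a layer of radius $cs$ along each sheet. Its height $h_i$ satisfies $|h_i|\le\min(\kappa s/2,\,C(1+|\zeta|)^\mu)$. By Lemma \ref{fine},
\begin{equation}\label{first}
\cX\le Cs^{-2+\epsilon},\qquad|\nabla h_i|\le Cs^{-1+\epsilon}\quad\text{in }\mathcal G.
\end{equation}
Set $h_i=0$ outside $\mathcal G$, and apply Lemma \ref{moment} with $S=T(u)$ and $\lambda=1$. In $\mathcal G$ we have $|N_i-\sigma_iI|\le Cs^{-2+\epsilon}$ by \eqref{Nest}, and
\[
M_i-\sigma_ih_iI=\int_{|t|<\kappa s}(t-h_i)\,T'\dd t+h_i(N_i-\sigma_iI).
\]
The last integral, taken over $\R$, vanishes for $e_i(t-h_i)$, by our normalization of $e_i$. For $u$ it is $O(s^{-1+\epsilon})$, by \eqref{reg}, \eqref{coer} and \eqref{first}. Thus $\cR\le Cs^{-1+\epsilon}$ in $\mathcal G$. Outside $\mathcal G$, the boundedness of $T$ gives $\cR\le C(1+|y|)^{2\mu}$. For $\zeta=(s,0)$, $s\ge C$ and $r\ge1$, inequality \eqref{dyadic} therefore yields
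\[
|K_r*\bar h-K_{2r}*\bar h|(\zeta)\le C\max(r,s)^{-1+\epsilon}.
\]
So $K_r*\bar h(\zeta)$ has a limit $(c_1,c_2,c_3)$ along dyadic $r\to\infty$. This limit is the same at all points of $\R^{n-1}$, because $|\nabla K_r*\bar h|\le Cr^{\mu-1}$ on $D_r$. At the origin the odd part has mean zero, so $\sum\sigma_ic_i=0$. Summing over $r$ and using \eqref{first}, we find
\[
|h_i(s,0)-c_i|\le Cs^{-1+\epsilon},\qquad|c_i|\le C.
\]

Now return to fixed coordinates. The limits $\lim_{s\to\infty}h_i(s,y)$ do not depend on $y$, by \eqref{first}. Since their weighted sum vanishes, a translation in $x$ makes all three equal to zero. The bound on the $c_i$ then says that $|\xi(y)|\le C$ for all $y$. Hence $|h_i(s,y)|\le Cs^{-1+\epsilon}$ for $s\ge s_0$, uniformly in $y$. All points in no phase are thus at bounded distance from $\Sigma$, and (i) follows from (A).

We insert the new bound on $h_i$ in \eqref{point}, and use \eqref{coer} and (i). For $s\ge s_0$ this gives
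\begin{equation}\label{second}
\cX\le Cs^{-4+\epsilon},\qquad\int_{|t|<\kappa s}(1+t^2)\big(|u-e_i|^2+|\nabla(u-e_i)|^2\big)\dd t\le Cs^{-2+\epsilon}.
\end{equation}
Therefore $U(y)-J_0$ and $\nabla_yU(y)$ have uniformly small tails in $H^1(\R^2)$ and $L^2(\R^2)$ respectively. With the $C^2$ bound on $u$, this proves (ii).
\end{proof}

\begin{proof}[Proof of (iii)]
If $n=2$, then $u$ minimizes $\cE$, by the density of $C_c^\infty$ in $H^1$. Let $n\ge3$. By the same density argument, $U$ minimizes $\int[\frac12\|\nabla U\|^2+\cE(U)]\dd y$ against all perturbations in $H^1(\R^n)$ with bounded support in $y$.

Given $V\in\cH$, compare $U$ with $V+\eta(y)(U-V)$, where $\eta=0$ on $B_R(y_0)$ and $\eta=1$ outside $B_{R+1}(y_0)$. Dividing by $R^{n-2}$ and letting $R\to\infty$, we get $\inf_y\cE(U(y))\le\cE(V)$. By (ii), $\cE$ attains its infimum in the closure of the slices. Every $J\in F$ is a bounded minimal planar solution satisfying \eqref{blow}, so it obeys (i) and \eqref{second}.

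Take $V=J\in F$ and $\varphi=u-J$. Since $\cW(J+\psi)\le C\|\psi\|_{H^1}^2$, the same comparison gives
\begin{equation}\label{lin}
\int_{B_R(y_0)}\Big[\tfrac12\|\nabla U\|^2+\cW(U)\Big]\le C\int_{B_{R+1}(y_0)\setminus B_R(y_0)}\int_{\R^2}\big(|\varphi|^2+|\nabla\varphi|^2\big)\dd x\dd y .
\end{equation}
The inner integral is bounded, and (iii) follows.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We normalize $u$ as in Theorem \ref{thm1}. The case $n=2$ is part of that theorem. The case $n=3$ is contained in the next lemma, in which $F$ is arbitrary.

\begin{lemma}\label{three}
If $n=3$, then $U$ is either a constant element of $F$, or an orbit as in Theorem \ref{thm3}{\rm(iv)}.
\end{lemma}
\begin{proof}
The action is finite by Theorem \ref{thm1}(iii). By elliptic estimates and \eqref{second}, $U$ is of class $C^2$ with values in $\cH$, with bounded derivatives. Equation \eqref{system} shows that $\frac12\|U'\|_{L^2}^2-\cW(U)$ is constant. Being integrable, it vanishes. The function $\cW(U(y))$ is integrable and Lipschitz, so it tends to $0$. By Theorem \ref{thm1}(ii), the two limit sets are compact connected subsets of $F$.

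Suppose that they share an element $J$, and take $y_k^\pm\to\pm\infty$ with $U(y_k^\pm)\to J$. On $[y_k^-,y_k^+]$, compare $U$ with the path that equals $J$ except for linear interpolations on the two extreme unit intervals. The action of this path tends to $0$. Hence $U\equiv J$.
\end{proof}

Now let $n\ge4$ and $F=\{J\}$, and assume \eqref{nondeg}. Set $\varphi=u-J$, and
\[
\alpha_i(s,y)=\int_{|t|<\kappa s}\varphi\cdot e_i'(t)\dd t,\qquad f(s,y)^2=\sum_i\int_{I_i(s)}\big(|\varphi|^2+|\nabla\varphi|^2\big)\dd t .
\]
The $\alpha_i$ measure the displacement of the sheets. The first lemma shows that they are the only obstruction to coercivity. The second shows that, for a solution, they are negligible far from the spine.

\begin{lemma}\label{slice}
There is $C_0$ such that, for every $L\ge1$ and some constant $C_L$,
\[
\|\varphi(\cdot,y)\|_{L^2}^2\le C_L\cW(U(y))+C_0\sum_i\int_L^\infty\alpha_i(s,y)^2\dd s\qquad\text{for all }y.
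\]
\end{lemma}
\begin{proof}
Let $Q(\psi)=\int_{\R^2}|\nabla\psi|^2+D^2W(J)\psi\cdot\psi$. This form is nonnegative. By (W3), for all large $l$ and all $\psi\in H^1(-l,l)$,
\[
\int_{-l}^l|\psi'|^2+D^2W(e_i)\psi\cdot\psi\ \ge\ c\int_{-l}^l|\psi|^2-C\Big(\int_{-l}^l\psi\cdot e_i'\Big)^2.
\]
On the whole line this is the spectral gap above $e_i'$. For the interval, use a partition of unity at scale $l$ and the positivity of $D^2W$ near the wells. As $s\to\infty$, $J-e_i$ tends to $0$ uniformly in the $i$-th wedge, while outside the wedges $J$ approaches the wells. Hence, for all large $L'\ge L$,
\begin{equation}\label{Qlow}
Q(\psi)\ge c\|\psi\|_{L^2}^2-C\sum_i\int_{L'}^\infty\alpha_i[\psi]^2\dd s-C\|\psi\|_{L^2(B_{CL'})}^2,
\end{equation}
where $\alpha_i[\psi]$ is defined like $\alpha_i$, and $c,C$ do not depend on $L'$.

Suppose the lemma fails with $C_L=k$ at $y_k$. Then $\cW(U(y_k))\to0$. By compactness and uniqueness, $\varphi_k=\varphi(\cdot,y_k)$ tends to $0$ in $H^1$. It also tends to $0$ uniformly, by the gradient bound. Let $\psi_k=\varphi_k/\|\varphi_k\|_{L^2}$. Taylor's formula gives $Q(\psi_k)\to0$, so $\psi_k$ is bounded in $H^1$. Since $Q\ge0$, every weak limit solves the linearized equation, and vanishes by \eqref{nondeg}. Thus $\psi_k\to0$ in $L^2_{\rm loc}$. Then \eqref{Qlow} gives $0\ge c-C/C_0$, which is false for $C_0$ large.
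\end{proof}

For $R\ge1$ and a function $G(s,y)$ on $\{s>0\}$, we use the norm
\[
[G]_R^2=\sup_{y_0}\fint_{B_R(y_0)}\int_0^\infty|G|^2\dd s\dd y.
\]
By Theorem \ref{thm1}, $[f]_R<\infty$. If $G$ is extended evenly in $s$, any average of its translates has norm at most $C[G]_R$.

\begin{lemma}\label{tail}
For large $L$ we have $[\alpha_i\mathbf 1_{\{s\ge L\}}]_R\le CL^{-1/2}[f]_R$, with $C$ independent of $R$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{moment} with $S=T(u)-T(J)$, $\lambda=0$ and $h_i=-\alpha_i/\sigma_i$. We claim that
\begin{equation}\label{Rlin}
\cR\le C(1+s)^{-3/4}f .
\end{equation}
For bounded $s$ this follows from $|S|\le C(|\varphi|+|\nabla\varphi|)$. For large $s$, the same bound holds outside the wedges with an extra factor $\ex^{-cs}$. It remains to estimate $M_i$ and $N_i$.

Linearizing at $e_i$, and using $e_i''=\nabla W(e_i)$, we have
\[
S'=\partial_t(e_i'\cdot\varphi)\,I+O\big(\delta\,(|\varphi|+|\nabla\varphi|)\big),\qquad\delta=|u-e_i|+|\nabla(u-e_i)|+|J-e_i|+|\nabla(J-e_i)|.
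\]
Multiply by $t$, integrate by parts, and use \eqref{second} for both $u$ and $J$. This gives $|M_i+\alpha_iI|\le Cs^{-3/4}f$.

For $N_i$, let $\hat u$ and $\hat J$ be the slices cut off by $\chi(t/\kappa s)$. Both maps are exponentially close to the wells in the cutoff region, so
\[
|N_i|\le C|\cW_1(\hat u)-\cW_1(\hat J)|+C\big(\|\nabla_\zeta\hat u\|_{L^2}+\|\nabla_\zeta\hat J\|_{L^2}+\ex^{-cs}\big)f.
\]
The functional $\cW_1$ is nonnegative and has a Lipschitz differential on $e_i+H^1$. Hence $\sqrt{\cW_1}$ is Lipschitz, and the first term is at most $C\big(\cW_1(\hat u)^{1/2}+\cW_1(\hat J)^{1/2}\big)f$. The bound on the excess in \eqref{second} now gives $|N_i|\le Cs^{-7/4}f$. This proves \eqref{Rlin}.

By \eqref{second}, $\alpha_i\to0$ uniformly as $s\to\infty$, so $K_r*\bar h\to0$ as $r\to\infty$. Let $\rho\ge L$ and $\rho\le s\le2\rho$. By \eqref{dyadic},
\[
|h(\zeta)|\le|h-K_{1/\rho}*\bar h|(\zeta)+C\sum_{r=2^j/\rho,\ j\ge0}\ \fint_{D_{Cr}(\zeta)}\cR .
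\]
We estimate the norm $[\,\cdot\,]_R$ of each term, restricted to $\rho\le s\le2\rho$. Since $|\nabla h|\le Cf$, the first term has norm at most $C\rho^{-1}[f]_R$. There are $O(\log\rho)$ terms with $r\le c\rho$, and by \eqref{Rlin} each has norm at most $C\rho^{-3/4}[f]_R$. For $r>c\rho$, inequality \eqref{Rlin} and the Cauchy--Schwarz inequality in $s$ give
\[
\fint_{D_{Cr}(\zeta)}\cR\le\frac Cr\fint_{B_{Cr}(y)}\|f(\cdot,y')\|_{L^2(0,\infty)}\dd y',
\]
which has norm at most $C\rho^{1/2}r^{-1}[f]_R$. Altogether, $[h\mathbf 1_{\{\rho\le s\le2\rho\}}]_R\le C\rho^{-1/2}[f]_R$. We conclude by summing over $\rho=2^jL$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm2}]
Averaging \eqref{lin} over the radii in $[R,2R]$, we obtain
\[
\sup_{y_0}\fint_{B_R(y_0)}\cW(U)\le\frac CR[f]_R^2 .
\]
Since $|\Delta\varphi|\le C|\varphi|$, the usual energy estimate and Lemmas \ref{slice} and \ref{tail} give
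\[
[f]_R^2\le C\sup_{y_0}\fint_{B_R(y_0)}\|\varphi(\cdot,y)\|_{L^2}^2\dd y\le\Big(\frac{CC_L}{R}+\frac{CC_0}L\Big)[f]_R^2 .
\]
Choose first $L$ and then $R$ so that the last factor is less than $1$. Then $f\equiv0$, that is, $u(x,y)=J(x)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Hypothesis (W1) is immediate, and (W2) holds because the tensions are equal. By \cite[Theorem 1.1 and Lemma 2.1]{geng3}, the minimal heteroclinics are unique up to translations, and the minimal planar solutions with a triple junction at infinity are the images of $u_*$ under isometries. Hence $F$ has one element.

One of the heteroclinics is $(-\frac12,v)$ with $v=\frac{\sqrt3}2\tanh(\frac{\sqrt6}2t)$, and the others are its images under rotations. Along it, $D^2W$ is diagonal. The first entry is $3+4v^2>0$, and the second gives the linearization of a scalar heteroclinic, whose kernel is simple. This proves (W3).

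To check \eqref{nondeg} we use the calibration of \cite{geng3}. Let
\[
\cN(u)=\sqrt2\begin{pmatrix}\frac{1+u_1}2-u_1^2&-\frac{u_2}2-u_1u_2\\[2pt]-\frac{u_2}2-u_1u_2&\frac{1-u_1}2-u_2^2\end{pmatrix}.
\]
Then $\nabla u_*=\cN(u_*)$ and $W=\frac12|\cN|^2+\frac13\det\cN$. For a planar map $v$, set $A=\nabla v-\cN(v)$. We have
\[
\cL(v)=\tfrac12|A|^2+\tfrac13\det A+\big(\cN+\tfrac13\operatorname{cof}\cN\big)(v):\nabla v-\tfrac13\det\nabla v.
\]
The columns of $\cN+\frac13\operatorname{cof}\cN$ are gradients, so the last two terms are null Lagrangians. The sum of the first two is at least $\frac13|A|^2$. Expanding at $u_*$, we find
\[
Q(\psi)\ge\tfrac23\int_{\R^2}|\nabla\psi-D\cN(u_*)\psi|^2\qquad\text{for all }\psi\in H^1.
\]
An $L^2$ solution of the linearized equation lies in $H^1$ and has $Q(\psi)=0$. It therefore satisfies $\nabla\psi=D\cN(u_*)\psi$, and is determined by $\psi(0)$. The derivatives $\partial_1u_*$ and $\partial_2u_*$ solve this first order system, and $\nabla u_*(0)=I/\sqrt2$. So $\psi$ is a directional derivative of $u_*$. Being square integrable, it is zero.
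\end{proof}

\section{Proof of Theorem \ref{thm3}}

We need the minimal cones with three phases in $\R^3$, for arbitrary tensions. Bernstein type theorems for such partitions are discussed in \cite[\S5]{alik}. The argument below uses a paired calibration in the sense of \cite{lm}.

\begin{lemma}\label{cones}
A minimal cone in $\R^3$ has one phase, or consists of two half-spaces, or is a model.
\end{lemma}
\begin{proof}
A tangent cone at a point $p\ne0$ is invariant in the direction of $p$, so it is flat or a model. Where it is flat, the interface is locally a smooth minimal cone by (C), hence a piece of a plane. The points of $S^2$ where three phases meet are isolated, since an accumulation point would have a tangent cone with a triple point off its spine. Hence the cone is spanned by a finite net of geodesic arcs, which meet in threes according to Young's law.

If the net has no vertex, it consists of at most one great circle. Otherwise, all its angles are less than $\pi$. By the Gauss--Bonnet formula each face is a disc, and so it is a convex polygon. The phases of its neighbours alternate, so it has an even number of sides. By Euler's formula, some face has two or four sides. If a face has two sides, its vertices are antipodal. Its neighbours are then lunes too, and the cone is a model.

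It remains to exclude a chamber $\Omega$ with four faces, say of phase $3$, whose neighbours have the phases $1,2,1,2$. Let $\lambda_j$, $j=1,\dots,4$, be the linear function that vanishes on the $j$-th face and is positive in $\Omega$, with $|\nabla\lambda_j|$ equal to the tension of that face. By Young's law, $|\nabla\lambda_j-\nabla\lambda_{j+1}|=\sigma_1$ for consecutive faces. Let $\eta$ be a logarithmic cutoff, equal to $1$ on $B_R$ and to $0$ outside $B_{R^2}$. We give to the $j$-th neighbour the cell
\[
A_j=\{z\in\Omega:\ \lambda_j(z)=\min_k\lambda_k(z)<\eta(z)\}.
\]
The boundary of $A_j$ consists of a part of the old face, a lid $\{\lambda_j=\eta\}$, and walls shared with the other cells. Walls between consecutive cells cost $\sigma_1$ per unit area. Walls between opposite cells cost nothing, as they separate equal phases. Apply the divergence theorem to the constant field $\nabla\lambda_j$ in $A_j$, and sum over $j$. The change of energy is
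\[
\sum_j\int_{\text{lid}_j}\big(|\nabla\lambda_j|-\nabla\lambda_j\cdot\mathbf n\big)-\sum_{j=1,2}|\nabla\lambda_j-\nabla\lambda_{j+2}|\ \text{area}(\partial A_j\cap\partial A_{j+2}),
\]
where $\mathbf n$ is the outer normal. The first sum is at most $C\sum_j\int_{\text{lid}_j}|\nabla\eta|^2\le C/\log R$.

If two opposite cells share a wall, the second sum is bounded below independently of $R$, and the energy decreases for large $R$. Otherwise the four cells meet along a segment. Near it, the new partition is a cylinder over a planar cone with four sectors. This is not minimal by (C), so a local modification gains an amount independent of $R$. In both cases we contradict minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By (B), $u$ has a blow-down which is a minimal partition. By monotonicity, this partition has a blow-down which is a minimal cone. By a diagonal argument, that cone is also a blow-down of $u$. We apply Lemma \ref{cones} to it.

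If the cone has a single phase, then by (B) $u$ is in that phase everywhere, and by (A) it is constant. If the cone consists of two half-spaces, Corollary \ref{two} gives (ii). If it is a model, then \eqref{blow} holds, and Theorem \ref{thm1} and Lemma \ref{three} give (iii) or (iv).
\end{proof}

\end{document}
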